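# Smooth globally F-regular varieties are rationally connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth projective globally F-regular variety is rationally connected, in every dimension and every positive characteristic. The same holds with local complete intersection singularities. We first show that dominant families of rational curves have the expected dimension, even when they are inseparable. We then adapt Shen's foliation and Frobenius tower to curves that need not be free.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p>0$. A normal variety $X$ is *globally F-regular* if, for every effective divisor $H$, some map $\mathcal O_X\to F^e_*\mathcal O_X(H)$ splits. Such varieties are the characteristic $p$ counterparts of varieties of Fano type, and they include all F-split smooth Fano varieties [SS].

In characteristic zero, varieties of Fano type are rationally connected: two general points lie on an *irreducible* rational curve [Ca, KMM, Zh]. The general results in characteristic $p$ give only *chains* of rational curves.

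- Smooth Fano varieties are rationally chain connected [Ca, KMM].
- So are projective globally F-regular threefolds when $p>5$ [G+, GNT].
- Jovinelly, Lehmann and Riedl recently proved that all projective globally F-regular varieties are rationally chain connected [JLR1].

The standard way to smooth a chain requires free rational curves. These are known to exist in special families [CZ, STZ], but a smooth Fano variety may have none [WW]. We obtain irreducible curves without them.

**Main Theorem.** *Let $X$ be a projective globally F-regular variety of dimension $n\ge1$ over $k$. Assume that $X$ is smooth, or more generally a local complete intersection (lci).*

1. *Every component of $\operatorname{Hom}(\mathbb P^1,X)$ whose members $f$ sweep out a dense subset of $X$ has the expected dimension $-K_X\cdot f+n$.*
2. *$X$ is rationally connected. Moreover, every finite set of closed points of $X$ lies on an irreducible rational curve.*

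In particular, **every F-split smooth Fano variety is rationally connected.**

We do not settle the case of non-lci singularities, and we do not claim separable rational connectedness. Some of Kollár's cyclic covers are lci and globally F-regular but carry nonzero pluriforms [JLR1], so their smooth loci contain no very free rational curve.

**Method.** Shen [Sh] glues free curves to obtain a canonical $p$-closed foliation and passes to the associated inseparable modification. He then shows that connectedness forces the resulting tower to stop. Tian [Ti] applied this foliation to Fano varieties that have a free curve.

In §2 we prove (1), which lets us glue non-free curves at generic points. In §3 we run Shen's argument for these curves. At the top of the tower their tangent vectors span. In §4 we use this to deform curves out of divisors, and in §5 we deduce (2).

We also borrow the combs of [KMM, GHS] and a jet count from [DL]. Lemma 2.2 is a logarithmic relative of the non-uniruledness theorem of [PZ]. Degenerations to large families of rational curves, as in Theorem 2.3, appear in characteristic zero in [JLR2].

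### Conventions and standard tools

The letter $\Omega$ denotes an algebraically closed extension of the ground field, enlarged whenever necessary. An $\Omega$-point of a variety is *generic* if it lies over the generic point. A *dominant curve* is a nonconstant map $f:\mathbb P^1_\Omega\to X_\Omega$ through a generic point. It induces an embedding $f^*:k(X)\to\Omega(t)$.

For distinct $c_1,\dots,c_m\in\mathbb A^1$, the *comb family* over $\mathbb A^m$ is the blow-up of $\mathbb P^1\times\mathbb A^m$ along the loci $\{t=c_j,\ \varepsilon_j=0\}$. Its central fibre is a handle with $m$ teeth. The $j$-th tooth has coordinate $u_j=\varepsilon_j/(t-c_j)$ and is attached at $u_j=0$.

We use the following facts.

**(D)** Let $\mathcal C\to T$ be a family of projective nodal curves over a smooth base, and let $W$ be lci. Let $f:C\to W$ be a map from a fibre, each component of which meets the smooth locus of $W$. Then
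$$\dim_f\operatorname{Hom}_T(\mathcal C,W)\ge -K_W\cdot f+\chi(\mathcal O_C)\dim W+\dim T.$$
See [Ko, II.1]. In the lci case this follows from the cotangent complex, since $\operatorname{Ext}^2(Lf^*L_W,\mathcal O_C)=0$. We allow non-separated $W$, for which Hom is an algebraic space [HR].

**(V)** A divisorial valuation of a function field restricts to a divisorial or trivial valuation of any intermediate field. This follows from Abhyankar's inequality.

**(M)** Let $L'/L$ be a finite extension of function fields over a perfect field, and let $S$ be a projective model of $L'$. The normalization in $L'$ of any sufficiently high model of $L$ dominates $S$, by flattening [RG]. Every normal projective model $Y_1$ has a projective birational modification that is smooth over all points of $Y_1$ of codimension at most two [Li].

**(I)** If $v$ is a divisorial valuation centred at a smooth closed point $x$, then $v\le C\operatorname{ord}_x$ on the local ring for some constant $C$ [Re].

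## 2. Dimensions of families of curves

Until Corollary 2.5, $X$ is any projective globally F-regular variety. Fix a nonzero rational top form $\omega$, and write $\mathsf C$ for the Cartier operator.

A *splitting* is an additive map $\varphi:\mathcal O_X\to\mathcal O_X$ with $\varphi(g^qh)=g\varphi(h)$ and $\varphi(1)=1$, where $q=p^e$. Put $N=q-1$. By duality there is $a\in k(X)^\times$ such that
$$\varphi(h)\,\omega=\mathsf C^e(ah\omega),\qquad D:=\operatorname{div}(a)-N\operatorname{div}(\omega)\ge0.$$

**Lemma 2.1.** *For each effective divisor $H$ there is a splitting with $D\ge H$ for which no local ring of $X$ has a nonzero proper $\varphi$-stable ideal. This persists over algebraically closed extensions of $k$.*

*Proof.* Global F-regularity gives a splitting with $D\ge H$. Call a non-generic point $x$ *bad* if $\varphi(\mathfrak m_x)\subset\mathfrak m_x$. There are finitely many bad points [KM]. Minimal primes of stable ideals are stable, so it suffices to remove the bad points.

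Given a bad point $x$, take sections $s\neq0$ and $s'$ of a very ample line bundle $A$, with $s(x)=0\ne s'(x)$. Choose $\psi:F^{e'}_*A\to\mathcal O_X$ with $\psi(s)=1$. Adding a multiple of $s$ to $s'$, we may assume $\psi(s')=1$. Then $\varphi'=\psi(s'\,\cdot)$ is a splitting with $\varphi'(s/s')=1$, so $x$ is not bad for $\varphi'$.

The image of an ideal under a splitting contains that ideal. Hence a bad point of $\varphi\circ\varphi'$ is bad for both factors. The divisor of $\varphi\circ\varphi'$ contains $D$, so we conclude by induction.

Over an algebraically closed extension $k'$, the finitely many bad points are permuted by $\operatorname{Aut}(k'/k)$. They therefore come from $X$, and there are none. ∎

Fix such a splitting. For a monic $s\in\Omega[t]$ of degree $Nm$, define
$$V_m=\{P\,dt:\deg P\le m-2\},\qquad \kappa_s:V_m\to V_m,\quad u\mapsto\mathsf C^e(su).$$

**Lemma 2.2.** *If $f$ is a dominant curve and $f^*a/s$ is an $N$-th power, then $\kappa_s$ is not nilpotent. In particular, taking $s=1$, the function $f^*a$ is not an $N$-th power.*

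*Proof.* Let $\Omega_0$ be a finitely generated field of definition for the data. Choose a maximal set of elements of $\Omega_0$ that are algebraically independent over $k(X)$. Replace $k$ by the algebraic closure of the field they generate. We may thus assume that $E=\Omega_0(t)$ is finite over $k(X)$.

Let $\alpha^N=a$ and $\widetilde E=E(\alpha)$. Let $E_1$ be the separable closure of $k(X)$ in $\widetilde E$. The nonzero top form $\eta=\omega/\alpha$ of $E_1$ satisfies
$$\mathsf C^e(h\eta)=\varphi(h)\eta\qquad(h\in k(X)).$$

Call a top form *holomorphic* if it is regular at every divisorial valuation. Let $w$ be such a valuation of $E_1$, with centre $x\in X$. The elements $h\in\mathcal O_{X,x}$ for which $h\eta$ is regular at $w$ form a nonzero $\varphi$-stable ideal. So $\eta$ is holomorphic, and it is fixed by $\mathsf C^e$.

Choose $q'=q^j$ with $E_1^{q'}\subset\widetilde E^{q'}\subset E_1$. The Grothendieck trace on top forms is transitive, commutes with $\mathsf C$, and preserves holomorphic forms. The trace from $E_1$ to $E_1^{q'}\cong E_1$ is $\mathsf C^{ej}$, which does not kill $\eta$. The trace of $\eta$ to $\widetilde E^{q'}\cong\widetilde E$ is therefore a nonzero holomorphic form $\theta$ of $\widetilde E$, fixed by $\mathsf C^e$.

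Since $\mu_N\subset\mathbb F_q$, the form $\theta$ transforms under $\operatorname{Gal}(\widetilde E/E)$ like $\alpha^{-1}$. Thus
$$\theta=s^{-1/N}P\,dt\wedge\mu,$$
where $P\in\Omega_0(t)$ and $\mu$ is a top form of $\Omega_0/k$.

The extension $\widetilde E/E$ is tame, so holomorphy gives $\operatorname{ord}_c(P\,dt)-\operatorname{ord}_c(s)/N>-1$ at each closed point $c$ of $\mathbb P^1_{\Omega_0}$. Hence $P\,dt\in V_m$.

With $s_i=s^{1+q+\dots+q^{i-1}}$, fixedness gives
$$P\,dt\wedge\mu=\mathsf C^{ei}(s_iP\,dt\wedge\mu).$$
If $\kappa_s^i=0$, then $s_iP$ has no monomial $t^b$ with $b\equiv-1\pmod{q^i}$. The right side then vanishes, a contradiction. ∎

For a map $f:C\to X_\Omega$ from a smooth projective curve through a generic point, put
$$\delta(f)=\sum_{c\in C}\{\operatorname{ord}_c(f^*a)/N\}\in\mathbb Z_{\ge0},$$
where braces denote fractional parts. If $K_X$ is Cartier along $f$, then
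$$\delta(f)=-K_X\cdot f-\deg\lfloor f^*D/N\rfloor.\tag{2.1}$$

**Theorem 2.3.** *Let $(C,o)$ be a pointed smooth projective curve of genus $g$ over $\Omega$, and let $x$ be a generic point. Let $M\subset\operatorname{Hom}(C,X_\Omega;\,o\mapsto x)$ be irreducible, and let $\delta$ be the value of $\delta(f)$ at its geometric generic point. Then $\dim M\le\delta+4g$.*

*Proof.* Put $m=\delta+2g$. If $m=0$, Lemma 2.2 shows that $M$ is the constant map. Assume $m\ge1$.

*Coordinates.* Embed $X$ in projective space with $x=(x_i)$ and $x_0=1$. Put $d=\deg f+2g$, and choose a rational function $t$ on $C$ with a simple pole at $o$. Line bundles of degree $2g$ are globally generated. So for the geometric generic $f$ there are functions
$$P_i=x_it^d+\cdots\in H^0(\mathcal O(d\,o)),\qquad s=t^{Nm}+\cdots\in H^0(\mathcal O(Nm\,o))$$
such that $f=(P_0:P_1:\cdots)$, the $P_i$ have at most $2g$ common zeros, and $f^*a/s$ is an $N$-th power.

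These functions are determined by the polynomial parts of their expansions in $1/t$. The non-leading coefficients of those parts define a point of an affine space. Its closure $\Sigma$ over $\Omega$ has dimension $\dim M$.

Give weight $j$ to the coefficients of $t^{d-j}$ in the $P_i$ and of $t^{Nm-j}$ in $s$. Let $\Sigma_0$ be the flat limit of $\lambda\cdot\Sigma$ as $\lambda\to0$. It has pure dimension $\dim M$ and contains the origin.

*Points of the limit.* A point of $\Sigma_0$ is a tuple of polynomials $(\bar P_i,\bar s)$. It arises from data $(f,P_i,s)$ as above over the fraction field of $R=\Omega[[\varpi]]$, together with some $0\ne\lambda\in\varpi R$.

Blow up the ideal $(1/t,\lambda)$ at $o$ in $C_R$. The exceptional curve $\Gamma$ has coordinate $\tau=\lambda t$, and the surface is regular along $\Gamma\setminus\{0\}$. The functions $\lambda^dP_i$ and $\lambda^{Nm}s$ restrict to $\bar P_i(\tau)$ and $\bar s(\tau)$. To see this, expand them in $\Omega$-bases whose elements have distinct pole orders.

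Thus $f$ induces a map $\bar f=(\bar P_i):\Gamma\to X_\Omega$ with $\bar f(\infty)=x$, and $\bar f^*a/\bar s$ is an $N$-th power.

*The locus in $\Sigma_0$ where $\kappa_{\bar s}$ is nilpotent has dimension at most $2g+1$.* On this locus $\bar f$ is constant, by Lemma 2.2. So $\bar P_i=x_i\bar P_0$ and $\bar s=h^N$ with $h$ monic. If $h$ had distinct roots $c,c'$, then $\kappa_{\bar s}$ would fix $h\,d\log\frac{\tau-c}{\tau-c'}$. Hence $h=(\tau-c)^m$.

Suppose $\bar P_0$ has a root other than $0$, $c$, and the specializations of the common zeros of the $P_i$. Then $f$ is undefined at that point of the surface. Resolving it produces a nonconstant exceptional rational curve through $x$. Since $\lambda^{Nm}s$ is a unit at the point, $a$ restricts to an $N$-th power on this curve. This contradicts Lemma 2.2. So $\bar P_0$ has at most $2g$ roots other than $0$ and $c$, which proves the assertion.

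*The same locus has codimension at most $m-1$.* It contains the origin. The operator $\kappa_{\bar s}$ is $v\mapsto(Av)^{(1/q)}$, where $A=(\bar s_{qi-j})_{1\le i,j<m}$ is formed from the coefficients of $\bar s$.

The pairs consisting of a matrix $A$ and a full flag strictly lowered by this operator form a vector bundle over the flag variety. Its total dimension is $(m-1)(m-2)$. It maps properly and generically injectively onto the set of matrices giving nilpotent operators. That set is therefore irreducible of codimension $m-1$ in a smooth variety, and its preimage has codimension at most $m-1$.

Hence $\dim M\le(m-1)+(2g+1)=\delta+4g$. ∎

**Lemma 2.4.** *Let $k\subsetneq K_0\subset k(X)$ be a subfield. There is a divisorial or trivial valuation $v$ of $k(X)$, trivial on $K_0$, whose residue field has a $k$-embedding in $\Omega(\tau)$ that does not send $K_0$ into $\Omega$.*

*Proof.* Let $\pi:X\dashrightarrow Z$ be the map to a projective model of $K_0$. Choose a nonconstant $h\in K_0$, and take $D\ge H:=\operatorname{div}_0(h)$. Let $X^\circ$ be the smooth open set on which $\pi$ and $h:X\dashrightarrow\mathbb P^1$ are defined.

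A geometric generic complete intersection curve lies in $X^\circ$ and meets $H$. Let $g$ be its genus. Precompose its inclusion with a Frobenius map of degree $p^j$ to get $f_j:C\to X^\circ_\Omega$. Choose $o\in C$ with generic image $x$.

By (D), $f_j$ lies in a component $M$ of $\operatorname{Hom}(C,X^\circ_\Omega;o\mapsto x)$ of dimension at least $-K_X\cdot f_j-ng$. If $h\circ f$ were independent of $f\in M$, then (2.1) would give $\delta(f)\le-K_X\cdot f_j-\lfloor p^j/N\rfloor$. For large $j$ this contradicts Theorem 2.3.

So $\pi\circ f$ varies along some curve in $M$, with smooth completion $T$. By the rigidity lemma, $C\times T\dashrightarrow Z_\Omega$ is undefined somewhere on $\{o\}\times T$. Resolving it gives a rational curve $\Gamma$ that maps nonconstantly to $Z_\Omega$ through the generic point $\pi(x)$. Take $v=\operatorname{ord}_\Gamma|_{k(X)}$, and apply (V) over a finitely generated field of definition. ∎

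**From now on $X$ is lci.**

**Corollary 2.5.** *Let $x$ be a generic point.*

1. *$\operatorname{Hom}(\mathbb P^1,X_\Omega;0\mapsto x)$ has dimension $-K_X\cdot f$ at each point $f$.*
2. *Consider a comb whose handle is contracted to $x$ and whose teeth are dominant curves $\gamma_i$ with $\gamma_i(0)=x$. This map extends to the comb family with all $\varepsilon_i=\varepsilon$, over a discrete valuation ring $R$ finite over $\Omega[[\varepsilon]]$, so that the section $t=\infty$ maps to $x$.*

*Proof.* Part (1) combines (D), (2.1) and Theorem 2.3. For (2), the space of such maps over the $\varepsilon$-line has dimension at least $1-\sum K_X\cdot\gamma_i$. By (1), its central fibre has smaller dimension. ∎

This proves part (1) of the Main Theorem.

## 3. Shen's tower without free curves

Inside the perfect closure $F_\infty$ of $k(X)$, define
$$K=\{h:f^*h\in\Omega\text{ for all dominant }f\},\qquad L=\{h:f^*h\in\Omega(t)\text{ for all dominant }f\}.$$
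The field $K$ is algebraically closed in $F_\infty$ and is the perfect closure of $K_0=K\cap k(X)$. The field $L$ is the union of all purely inseparable extensions to which every dominant curve lifts.

Dominant curves exist, by Lemma 2.4 applied to the whole field $k(X)$. So $r=\operatorname{trdeg}_KL\ge1$. For a generic point $x$, let $\Omega_x$ be the algebraic closure of $k(x)$.

**Lemma 3.1.** *For some dominant curve $f$ with $f(0)=x$, the closure of the image of $f$ in $X_{\Omega_x}$ has dimension $r$.*

*Proof.* Such closures are irreducible. By Corollary 2.5, any two lie in a third, so there is a largest one, $Z_x$. It is Galois invariant, hence defined over the perfect closure of $k(x)$. There is a closed set $\Gamma\subset X\times X$ whose fibre over each generic $x$ is $Z_x$. It contains every pair of points on a dominant curve.

Let $x,y$ be generic points on one dominant curve. Glue this curve at $y$ to an independent generic curve sweeping out $Z_y$, and smooth. Specializing pairs of points shows that $\{x\}\times Z_y\subset\Gamma$. By symmetry, $Z_x=Z_y$.

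Thus the ratios of the Chow coordinates of $Z_x$, viewed in $F_\infty$, lie in $K$. Since $x\in Z_x$, we get $r\le\dim Z_x$. The reverse inequality holds because the elements of $K_0$ are constant on $Z_x$. ∎

Rational connectedness will therefore follow from $K=k$. First we show that the tower stops.

**Lemma 3.2.** *$L$ is finite over $F=k(X)K$.*

*Proof.* The curve $f$ of Lemma 3.1 embeds $\operatorname{Frac}(F\otimes_K\Omega_x)$ in $\Omega(t)$. By (V), $\operatorname{ord}_t$ restricts to a divisorial valuation centred at the smooth point $x$ of a model. Let $C$ be the constant in (I).

Let $b\in L\setminus F$, and choose $i$ minimal with $h=b^{p^i}\in F$. Then $h\notin F^p$, so $h-h(x)$ has order one at the generic point $x$. Its pullback has order at least $p^i$. Hence $p^i\le C$, and $L$ lies in the finite extension $F^{1/p^j}$ for some $j$. ∎

Let $Y$ be the normalization in $L$ of the closure of $\operatorname{Spec}F\to X_K$. It is a projective $K$-variety of dimension $r$, finite over $X_K$. All dominant curves lift to $Y$.

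The families in Corollary 2.5 also lift, after a finite extension of $R$. Indeed, their total spaces are normal, and the section at infinity fixes the embedding $K\to\Omega$. Let $y\in Y(\Omega)$ correspond to $x$, and put $v_i=\gamma_i'(0)\in T_yY$. For $h\in L$ we have, formally along the handle,
$$h=h(y)+\sum_i\sum_{j\ge1}b_{ij}\Big(\frac{\varepsilon}{t-c_i}\Big)^j,\qquad b_{ij}\in R,\quad b_{i1}\equiv dh(v_i)\pmod{\mathfrak m_R}.\tag{3.1}$$
To see this, expand $h$ at each node as a series in $t-c_i$ plus $\sum_{j\ge1} b_{ij}u_i^j$. Modulo any power of $\varepsilon$, subtracting the latter sums leaves a function on $\mathbb P^1$ without poles.

**Proposition 3.3.** *The vectors $\gamma'(0)$, for dominant curves with $\gamma(0)=y$, span $T_yY$.*

*Proof.* Let $S$ be their span. It is invariant under field automorphisms fixing $y$, so it is defined over $F_\infty$. We use two observations.

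- (a) If $h\in L$ and $dh|_S=0$, then $h^{1/p}\in L$. Indeed, $h$ has zero derivative on every dominant curve.
- (b) A homogeneous symmetric differential with coefficients in $L$ that vanishes on all dominant curves vanishes on $S$. Indeed, by (3.1) it vanishes on $\sum v_i/(t-c_i)^2$, and such vectors fill $S$ as the teeth vary and are rescaled.

*$S$ is defined over $L$.* In a suitable basis $\xi_1,\dots,\xi_r$ of the differentials of $L/K$, the space $S$ has equations
$$\xi_j=\sum_{i\le s}A_{ji}\xi_i\qquad(j>s),\quad A_{ji}\in F_\infty.$$
Let $q'$ be the least power of $p$ for which all $A_{ji}^{q'}$ lie in $L$. Suppose $q'>1$. Raise the equations to the power $q'$ and differentiate along a dominant curve. By (b),
$$\sum_{i\le s}d(A_{ji}^{q'})\,\xi_i^{q'}=0\quad\text{on }S.$$
The monomials $\xi_{i'}\xi_i^{q'}$ are distinct, so each $d(A_{ji}^{q'})$ vanishes on $S$. Now (a) contradicts minimality. Thus $S$ comes from a subspace $\mathcal D\subset\operatorname{Der}_KL$.

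*$\mathcal D$ is closed under brackets.* Let $\theta=\sum g_l\,dh_l$ annihilate $\mathcal D$. It pulls back to zero on a smoothing with two teeth. Substitute (3.1) and take the residue at $c_1$. Exact forms have no residue, so
$$0=\operatorname{Res}_{c_1}\theta\equiv-\frac{\varepsilon^2}{(c_1-c_2)^2}\,d\theta(v_1,v_2)\pmod{\varepsilon^2\mathfrak m_R}.$$
Hence $d\theta|_S=0$, as required.

*$\mathcal D$ is closed under $p$-th powers.* The map $\partial\mapsto\partial^p\bmod\mathcal D$ is $p$-linear. So it suffices to check that it vanishes on each nonzero $\gamma'(0)$. The branch $\gamma$ is smooth and tangent to $\mathcal D$, so $d/dt$ extends to a formal section $\partial$ of $\mathcal D$ at $y$. Then $\gamma^*\partial^p=(d/dt)^p\gamma^*=0$, so $\partial^p$ vanishes at $y$.

If $\mathcal D\neq\operatorname{Der}_KL$, Jacobson's correspondence gives $h\in L\setminus L^p$ killed by $\mathcal D$. This contradicts (a). ∎

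## 4. Deforming curves at the top of the tower

To avoid resolution of singularities, we use the *universal smooth model* $\mathcal Y$ of $L/K$. It is obtained by gluing all smooth affine models, identifying points that have the same local ring. It is smooth, irreducible and locally of finite type, but usually not separated. Write $T$ for its tangent bundle.

Let $A$ be a nonzero effective divisor on $\mathbb P^1$. Call $f:\mathbb P^1_\Omega\to\mathcal Y_\Omega$ *$A$-flat* if the restriction map
$$\operatorname{Hom}(\mathbb P^1,\mathcal Y_\Omega)\to\operatorname{Hom}(A,\mathcal Y_\Omega)$$
has the least possible fibre dimension, $\chi(f^*T(-A))$, at $f$. The source is then lci at $f$ and the target is smooth, so the map is flat there. This condition is open, and it passes to smaller divisors.

Call a geometric point $y$ *flexible* if the vectors $f'(0)$, for $[0]$-flat curves with $f(0)=y$, span $T_y$. Flat maps are open, so the flexible points form an open set $U\subset\mathcal Y$. If $f$ is $2[c]$-flat, then $f(c)\in U$.

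**Proposition 4.1.** *$U$ is nonempty.*

*Proof.* Choose a finite map $\pi:Y\to\mathbb P^r_K$ that is étale over the complement of a hypersurface $B$. Let $y$ be generic, with image $x$ in $X$.

Choose $r$ dominant curves through $y$ with independent tangent vectors. Replace them by generic members of components of $\operatorname{Hom}(\mathbb P^1,X_{\Omega_x};0\mapsto x)$ containing them. Independence persists, because specializations lift to $Y$ by normality.

Take as teeth many copies of each curve, reparametrized by $u\mapsto\lambda_i u$ with independent variables $\lambda_i$. Attach them at distinct points $c_i\in k$ of a contracted handle. Let $f$ be the geometric generic fibre of a smoothing given by Corollary 2.5.

Lift $f$ to $\mathcal Y$ as follows. Where $\pi f(c)\notin B$, use $Y$ itself. At the remaining points $c$, use the ring of the divisorial valuation $\operatorname{ord}_c|_L$. Let $\rho_c$ be the order at $c$ of the pullback of the Jacobian of $\pi$. Then
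$$-K_{\mathcal Y}\cdot f=(r+1)\deg(\pi f)-\sum\rho_c.$$
Each point over $B$ specializes to a tooth, away from its node.

**Claim.** *Let $\gamma$ be a tooth, and put $\ell=\deg(\pi\gamma)$ and $d=-K_X\cdot\gamma$. If enough copies were used, the points $t_1,\dots,t_b$ over $B$ that specialize to this tooth satisfy*
$$\sum\rho_{t_j}\le(r+1)\ell-d.$$

Granting this, we have $-K_{\mathcal Y}\cdot f\ge-K_X\cdot f$. Deformations of $f$ in $\mathcal Y$ fixing $f(\infty)$ map quasi-finitely to deformations in $X$. By Corollary 2.5(1), $f$ is therefore $[\infty]$-flat.

By (3.1), the tangent direction of $f$ at infinity specializes to $\sum v_i$. This vector lies in no hyperplane defined over $\Omega_x$. The span of the tangent vectors of all flat curves at $y$ is defined over $\Omega_x$, so $y\in U$.

*Proof of the claim.* The coefficients of $\pi\gamma$ have transcendence degree $r+d$ over $K$. In particular $d\le(r+1)\ell$, which settles the case $b=0$.

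Assume $b>0$, and say the tooth is attached at $c_1=0$. Put $\nu=(r+1)\ell+1$ and $m=2\nu b$. Since $b\le\ell\deg B$, the number $m$ is bounded independently of the number of teeth. Enlarge $R$ so that all $t_j\in\varepsilon R$.

Choose affine coordinates $z$ on $\mathbb P^r_K$ that are finite at all the points $\pi f(t_j)$. Let $Q$ be the monic polynomial of degree $\ell$ whose roots are the poles of $z(t)$ specializing to this tooth. Put $P=\prod(t-t_j)$. Then $Qz\in R[[t]]^r$. Let $G$ be its remainder modulo $P^{2\nu}$. We estimate the transcendence degree of the field $K(Q,G)$ generated by the coefficients of $Q$ and $G$.

*Upper bound.* The vector $G$ is determined by $Q$, the $t_j$, and the jets $z\bmod(t-t_j)^{2\nu}$. Put $\mu_j=\min(\rho_{t_j},\nu)$.

In a smooth chart, consider the jets of length $2\nu$ that are centred over $B$ and along which the Jacobian matrix modulo $t^\nu$ has kernel of dimension at least $\mu_j$. This closed set has dimension at most $2\nu r-1$. By Smith normal form, it contains the jet of $f$ at $t_j$.

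Adding $t^\nu$ times a kernel vector preserves this set and does not change the image under $z$. The image therefore has dimension at most $2\nu r-1-\mu_j$. Hence
$$\operatorname{trdeg}_KK(Q,G)\le\ell+rm-\sum\mu_j.$$

*Lower bound.* Consider the residue field of the valued field $K(Q,G,\varepsilon)$. Since $m>\ell$, the difference $z-G/Q$ reduces to zero after the substitution $t=\varepsilon/u$. So the residue field contains the coefficients of $\pi\gamma$.

By (3.1), the vector $(G-Qz(y))/\varepsilon$ is integral and reduces to
$$t^\ell\sum_i\frac{dz(v_i)}{t-c_i}\pmod{t^m}.$$
So the residue field also contains the Taylor coefficients of orders $1,\dots,m-\ell-1$ of $\sum_{i\ge2}dz(v_i)/(t-c_i)$. These are linear forms in the $\lambda_i$ with $i\ge2$. With enough copies they are independent, by the Vandermonde determinant.

The residue field thus has transcendence degree at least $r+d+r(m-\ell-1)$. The valuation is nontrivial, so the transcendence degree of $K(Q,G,\varepsilon)$ is at least one more. Hence
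$$\operatorname{trdeg}_KK(Q,G)\ge d+r(m-\ell).$$

Together the two bounds give $\sum\mu_j\le(r+1)\ell-d<\nu$. So $\mu_j=\rho_{t_j}$ for all $j$, and the claim follows. ∎

**Lemma 4.2.** *Let $f:\mathbb P^1_\Omega\to\mathcal Y_\Omega$, possibly constant, meet $U$. For every $A$ there is an $A$-flat curve agreeing with $f$ on $A$. In particular, $f$ lies entirely in $U$.*

*Proof.* Enlarge $A$ so that $H^0(f^*T(-A))=0$, and put $h=h^1(f^*T(-A))$. A polar part $v/(t-c)$ with $v\in T_{f(c)}$ defines a class in $H^1(f^*T(-A))$. By Serre duality these classes span, even when finitely many $c$ are excluded. So we can attach $2h$ teeth, each $[0]$-flat, whose tangent vectors $v_j$ give two bases. Let $d$ be the sum of their anticanonical degrees.

Let $\mathcal H$ be the germ, at this comb, of the space of maps from the comb family that agree with $f$ on $A$. By (D), $\dim\mathcal H\ge d+h$.

Let $I$ index either basis. We claim that along an arc in $\mathcal H$ with $\varepsilon_j=0$ for all $j\notin I$, every $\varepsilon_j$ vanishes. Suppose not, and let $a$ be their least order in the parameter $\varpi$ of the arc.

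Modulo $\varpi^a$, the map on the handle is $f$, because $H^0=0$. Modulo $\varpi^{a+1}$, it differs from $f$ by $\varpi^a$ times a rational section of $f^*T(-A)$. The polar parts of this section are the reductions of $(\varepsilon_j/\varpi^a)v_j/(t-c_j)$. This gives a nontrivial relation in the basis $I$, a contradiction.

The locus where all $\varepsilon_j$ vanish has dimension $d$, and we have just cut it out set-theoretically by either set of $h$ parameters. Hence $\dim\mathcal H=d+h$, and each locus $\{\varepsilon_j=0\}$ has smaller dimension.

There are therefore nearby points where all $\varepsilon_j\ne0$. At such a point the space is the product of $\mathbb G_m^{2h}$ with the space of maps from $\mathbb P^1$ agreeing with $f$ on $A$. The latter has dimension $d-h$, which is $A$-flatness.

For the last assertion, take $A=2[c]$. ∎

**Lemma 4.3.** *If the local ring of $y\in\mathcal Y$ dominates that of $y_0\in U$, then $y\in U$.*

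*Proof.* Apply Lemma 4.2 to the constant curve at $y_0$, with $A=(m+1)[0]$. The $m$-jets at $y_0$ realized by rational curves then include a neighbourhood of the constant jet. Rescaling the parameter shows that all $m$-jets are realized.

Write $\mathcal O_y$ as a localization of $\mathcal O_{y_0}[h_1/h_0,\dots,h_s/h_0]$. Choose an arc through $y$ on which $h_0\ne0$, and take $m>\operatorname{ord}h_0$. A rational curve with the same $m$-jet at $y_0$ lifts, near $0$, to the chart of $y$ and passes through $y$. The lifted curve meets $U$, so Lemma 4.2 applies. ∎

**Proposition 4.4.** *$U$ contains the point of $\mathcal Y$ defined by any divisorial valuation $v$ of $L/K$.*

*Proof.* By Lemma 3.1, the two-point evaluation of some family of rational curves dominates $Y\times_KY$. Choose a general smooth closed point $y_0$ of $Y$, so that $y_0\in U$. Cutting down the family through $y_0$ gives a dominant map $\mathbb P^1\times M\to Y$ that contracts $\{0\}\times M$ to $y_0$, with $\dim M=r-1$.

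Extend $v$ to a divisorial valuation $w$ of $K(M)(t)$. By (V), there is a normal projective model $\overline M$ on which the centre $\zeta$ of $w$ has codimension at most one.

By (M), choose a normal projective model $Y_1\to Y$ on which $v$ is a divisor and whose normalization $S_1$ in $K(M)(t)$ maps to $\overline M$. Choose a modification $Y_2\to Y_1$ such that $Y_2$ is smooth at all points lying over points of codimension at most two.

Blow up closed points of $\mathbb P^1$ over $\mathcal O_{\overline M,\zeta}$ to get a scheme $\mathcal S$ mapping to both $S_1$ and $Y_2$. The image in $S_1$ of any point of $\mathcal S$ lies over $\zeta$ or over the generic point of $\overline M$. Its closure therefore has dimension at least $r-2$. Since $S_1\to Y_1$ is finite, $\mathcal S$ maps into the smooth locus of $Y_2$, and hence to $\mathcal Y$.

The fibre of $\mathcal S$ over $\zeta$ is a connected union of rational curves. Its point on the section $t=0$ maps into $U$, by Lemma 4.3. By Lemma 4.2, the whole fibre maps into $U$. This fibre contains the centre of $w$, whose image is $v$. ∎

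## 5. Proof of rational connectedness

Suppose $K\ne k$. Apply Lemma 2.4 to $K_0$ to obtain a valuation $v$. If $v$ were trivial, it would give a dominant curve on which $K_0$ is not constant, contrary to the definition of $K$. So $v$ is divisorial.

Its extension to $L$ is divisorial over $K$, and it is flexible by Proposition 4.4. Choose a $[0]$-flat curve $\gamma$ at a geometric point over $v$, transverse to the corresponding divisor. Then $\gamma$ is dominant.

*Descent to a model over $k$.* A quasi-compact open neighbourhood of $\gamma$ descends to a smooth morphism $W\to Z$. Here $Z$ is a smooth affine $k$-variety with function field $K_0^{1/p^i}$ for some large $i$. The field $L'=k(W)$ is finite and purely inseparable over $k(X)$.

Let $\mathcal Y'$ be the universal smooth model of $L'/k$, with tangent bundle $T'$. Let $y'\in\mathcal Y'$ be the point given by $v$. Deformations of $\gamma$ fixing a point stay in a fibre of $W\to Z$, and that fibre has trivial normal bundle. So $\gamma$ is also $[0]$-flat in $\mathcal Y'$. Thus a dominant $[0]$-flat curve passes through every geometric point over $y'$.

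*A handle on which $K_0$ varies.* After replacing $\tau$ by a $p$-power root, Lemma 2.4 embeds the residue field of $y'$ in $\Omega(\tau)$. This gives a rational map $f:\mathbb P^1_\Omega\dashrightarrow\mathcal Y'_\Omega$ on which $K_0$ is not constant.

This map extends over each missing point $c$. Indeed, by (V), the composite of $v$ with $\operatorname{ord}_c$ has residual transcendence degree at least $n-2$. Its centre has codimension at most two on some normal projective model on which $v$ is a divisor. By (M), its centre is smooth on a higher model, and we use that model near $c$.

*Smoothing.* Attach $m>h^1(f^*T')$ dominant $[0]$-flat teeth at points of $f$ lying over $y'$. Let $d$ be the sum of their anticanonical degrees. The space of maps from the comb family has dimension at least
$$\chi(f^*T')+d+m>h^0(f^*T')+d.$$
The right side bounds the dimension of the locus where all $\varepsilon_j$ vanish. So some one-parameter deformation smooths at least one node.

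The main component of its generic fibre specializes to the handle together with at least one tooth. It is dominant because the tooth is dominant. The field $K_0$ is not constant on it because $K_0$ is not constant on the handle. Its image in $X$ contradicts the definition of $K$.

Therefore $K=k$ and $r=n$. By Lemma 3.1, $X$ is rationally connected.

*Finite sets.* Each closed point $x_i\in X$ is the centre of a divisorial valuation of $L$. By Proposition 4.4 and the openness of $U$, there is a closed point $y_i\in U$ at which $\mathcal Y\dashrightarrow X$ is defined and has value $x_i$. We join the $y_i$ by induction, starting with a constant curve.

Suppose $f$ passes through $y_1,\dots,y_{m-1}$ along a divisor $A$. By Lemma 4.2 we may assume that $f$ is $(A+[c])$-flat for some $c\notin A$. Likewise, choose a $([0]+[\infty])$-flat curve $g$ with $g(\infty)=y_m$.

As these curves move with the $y_i$ fixed, the points $f(c)$ and $g(0)$ fill nonempty open subsets of the irreducible scheme $\mathcal Y$. So we can arrange $f(c)=g(0)$ while keeping both flatness conditions.

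By flatness, the space of maps from the resulting nodal curve with the $y_i$ fixed has the expected dimension. By (D), the node can then be smoothed with the $y_i$ fixed. The image in $X$ of the smoothed curve is an irreducible rational curve through all the $x_i$. This completes the proof of the Main Theorem. ∎

## References

- [Ca] F. Campana, *Connexité rationnelle des variétés de Fano*, Ann. Sci. ENS 25 (1992).
- [CZ] Q. Chen, Y. Zhu, *Very free curves on Fano complete intersections*, Algebr. Geom. 1 (2014).
- [DL] J. Denef, F. Loeser, *Germs of arcs on singular algebraic varieties and motivic integration*, Invent. Math. 135 (1999).
- [G+] Y. Gongyo, Z. Li, Z. Patakfalvi, K. Schwede, H. Tanaka, R. Zong, *On rational connectedness of globally F-regular threefolds*, Adv. Math. 280 (2015).
- [GHS] T. Graber, J. Harris, J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).
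- [GNT] Y. Gongyo, Y. Nakamura, H. Tanaka, *Rational points on log Fano threefolds over a finite field*, J. Eur. Math. Soc. 21 (2019).
- [HR] J. Hall, D. Rydh, *Coherent Tannaka duality and algebraicity of Hom-stacks*, Algebra Number Theory 13 (2019).
- [JLR1] E. Jovinelly, B. Lehmann, E. Riedl, *Globally F-regular varieties are rationally chain connected*, arXiv:2611.25068.
- [JLR2] E. Jovinelly, B. Lehmann, E. Riedl, *Finding large families of rational curves through Bend-and-Break*, arXiv:2608.27696.
- [KM] S. Kumar, V. Mehta, *Finiteness of the number of compatibly split subvarieties*, IMRN (2009).
- [KMM] J. Kollár, Y. Miyaoka, S. Mori, *Rationally connected varieties*, J. Algebraic Geom. 1 (1992); *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992).
- [Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
- [Li] J. Lipman, *Desingularization of two-dimensional schemes*, Ann. of Math. 107 (1978).
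- [PZ] Z. Patakfalvi, M. Zdanowicz, *Ordinary varieties with trivial canonical bundle are not uniruled*, Math. Ann. 380 (2021).
- [Re] D. Rees, *Izumi's theorem*, in Commutative Algebra, MSRI Publ. 15, 1989.
- [RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).
- [Sh] M. Shen, *Foliations and rational connectedness in positive characteristic*, J. Algebraic Geom. 19 (2010); arXiv:0906.0818.
- [SS] K. Schwede, K. Smith, *Globally F-regular and log Fano varieties*, Adv. Math. 224 (2010).
- [STZ] J. Starr, Z. Tian, R. Zong, *Weak approximation for Fano complete intersections in positive characteristic*, Ann. Inst. Fourier 72 (2022).
- [Ti] Z. Tian, *Separable rational connectedness and stability*, arXiv:1312.4238.
- [WW] J. Waldron, J. Witaszek, *An irregular smooth Fano fourfold in positive characteristic*, arXiv:2609.29924.
- [Zh] Q. Zhang, *Rational connectedness of log Q-Fano varieties*, J. Reine Angew. Math. 590 (2006).
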